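\documentclass[11pt]{article}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Layers, lifted barriers, and the gap of greedy allocation on vertex-transitive graphs}
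\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Greedy graphical allocation sends every ball to the less loaded endpoint of a random edge. Peres suggested that its gap is governed by the Gaussian free field of the graph. We prove this, up to a power of $\log N$, for every bounded-degree vertex-transitive graph with $N$ vertices and diameter $D\le N^{1-\eps}$. At all times the expected gap is at most $(1+D/\sqrt N)\log^{O(1)}N$, and from time $D^2$ on a lower bound of the same form holds. No expansion, doubling, or commutativity is assumed. It follows that greedy has polylogarithmic gap on a family of bounded-degree vertex-transitive graphs if and only if $D\le\sqrt N\log^{O(1)}N$. The proof rewrites the process level by level as a monotone map whose derivatives are products of local averages. A multiscale argument shows that these averages connect most pairs of distant edges, and a barrier that is lifted at the exceptional edges turns this into a uniform estimate.
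\end{abstract}

\noindent\textbf{Keywords.} Graphical balanced allocation; greedy rule; vertex-transitive graphs; Gaussian free field; entropy; multiscale analysis.

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.} Primary 60K35; Secondary 60J27, 68W20, 05C81.

\section{Introduction}

Let $G=(V,E)$ be a connected $d$-regular graph with $N\ge3$ vertices and diameter $D$. Balls arrive at its edges according to independent rate-one Poisson processes. Greedy allocation gives each ball to the endpoint holding fewer balls, and a fair coin decides ties. Let $X_t$ be the load vector at time $t$, with $X_0=0$, and put
\[
 \Gap(x)=\max_vx_v-\min_vx_v .
\]
The basic question is how the geometry of $G$ determines the gap after arbitrarily many balls. Peres suggested that, up to a logarithmic factor, the answer is the range of the Gaussian free field on $G$; see \cite[Section~1]{BF}. Okechukwu \cite{Ok} recently obtained lower bounds at this scale on cycles, cylinders, and tori. The published upper bounds miss the prediction by a power of $N$ on transitive graphs of polynomially small expansion. Our main result supplies the upper bound.

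\begin{theorem}[Upper bound on transitive graphs]\label{thm:main}
For every $d\ge2$ and $\eps>0$ there is a constant $C$ such that, if $G$ is vertex-transitive and $D\le N^{1-\eps}$, then for every $t\ge0$,
\[
 \E\Gap(X_t)\le C\Bigl(1+\frac D{\sqrt N}\Bigr)\log^CN .
\]
The gap exceeds the right side with probability at most $Ce^{-\log^2N}$. Both statements also hold after any fixed number of allocations.
\end{theorem}

Let $\mathcal L^+$ be the pseudoinverse of the graph Laplacian. Write $\mathcal R(G)=\E(\max\eta-\min\eta)$, where $\eta$ is the centered Gaussian vector with covariance $d\mathcal L^+$.

\begin{theorem}[Free field scale]\label{thm:gff}
Under the same hypotheses there are $c,C>0$, depending only on $d$ and $\eps$, such that for every $t\ge D^2$,
\[
 \frac{c\,\mathcal R(G)}{\log^2N}\le\E\Gap(X_t)\le C\,\mathcal R(G)\log^CN .
\]
\end{theorem}

The next statement needs no assumption on the diameter.

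\begin{corollary}[When greedy is nearly optimal]\label{cor:iff}
For a family of connected vertex-transitive graphs of bounded degree, the following are equivalent:
\begin{enumerate}
\item[(i)] $\sup_t\E\Gap(X_t)\le\log^{O(1)}N$;
\item[(ii)] $\mathcal R(G)\le\log^{O(1)}N$;
\item[(iii)] $D\le\sqrt N\log^{O(1)}N$.
\end{enumerate}
\end{corollary}

Every strategy has gap $\Omega(\log N)$ \cite{BF}. The corollary therefore identifies exactly the bounded-degree transitive graphs on which comparing two loads is as good, up to logarithms, as any use of global information. Examples include the Heisenberg group modulo $n$, where the expansion bound is of order $N^{1/3}\log N$, and the product of an $n$-cycle with a transitive expander on $n$ vertices, where it is of order $N^{1/2}\log N$. On the torus $C_n\square C_k$ with $n^\eps\le k\le n$, Theorem~\ref{thm:main} matches the lower bound $\sqrt{n/k}$ of \cite{Ok} up to logarithms.

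The results have two limitations. The exponent $C$ is large, whereas Peres proposed a single logarithm. Also, Theorems~\ref{thm:main} and~\ref{thm:gff} do not cover graphs of diameter $N^{1-o(1)}$, such as the cycle.

\paragraph{Related work.}
Two-choice allocation goes back to Azar, Broder, Karlin, and Upfal \cite{ABKU}, and its graphical form to Kenthapadi and Panigrahy \cite{KP}. Peres, Talwar, and Wieder \cite{PTW} proved that the greedy gap is $O(\phi^{-1}\log N)$, where $\phi$ is the edge expansion. Olesker-Taylor, Sauerwald, and Zanetti \cite{OSZ} bounded the average load difference across an edge in equilibrium. Lemmas~\ref{lem:peak} and~\ref{lem:first} adapt the potential functions of these two papers. Polylogarithmic gaps without expansion were achieved by Bansal and Feldheim \cite{BF}, and sharpened in \cite{Ok2}, using strategies that read distant loads. Upper bounds in terms of effective resistance are known for two models with linear drift: dynamic averaging \cite{Kr} and the smoothed threshold rule of \cite{Ok}. The greedy drift depends only on the signs of load differences, so those arguments do not apply to it.

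The closest work is \cite{Ok}, which represents the response to one extra ball by a product of projections and derives lower bounds from it. The sweeps of Section~\ref{sec:layers} are a counterpart of that representation for two arbitrary solutions. Compensating for a vanishing conductance by waiting until it reappears is an idea of Mourrat and Otto \cite{MO}, applied to interface models by Dario \cite{Da}. Their arguments take place on lattices and use moments of the waiting time, which we do not have. Our use of entropy follows Nash \cite{Na}, and comparison with a forced stationary solution is familiar from stochastic homogenization \cite{CSW}. The geometric input is due to Tessera and Tointon \cite{TT1,TT2}.

\paragraph{Proof overview.}
We index the process by load level instead of time. The state at level $k$ records, for each edge, when both endpoints reach load $k$. It evolves by a monotone map driven by independent exponential variables. The difference of two solutions evolves by local averaging, but a full average at a vertex is guaranteed only when one of the solutions has room to spare there. We call such a vertex active. The difficulty is that a vertex may stay inactive for a very long time.

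To control this, we compare solutions restarted from a flat state every $T$ steps, for dyadic $T$. Doubling $T$ destroys activity at a fraction of about $\sigma_T^2/T$ of all space-time points, where $\sigma_T$ is the typical fluctuation after $T$ steps. A route of length $\sqrt T$ usually survives this loss if $\sigma_T^2$ is at most about $\sqrt T$. This is where the diameter assumption enters. When a route is blocked, we wait for an independent restart. Section~\ref{sec:join} iterates this over $O(\log\log N)$ scales.

Some edges remain exceptional. On a graph of rapid growth they are close to every vertex, so they cannot be removed by localization. Instead we build a reference solution that is pushed upward at these edges. Its law is invariant, so the push costs little on average. Tracing an excess over this barrier backward in time gives a dichotomy: the weight carrying the excess either spreads out and sees only local averages, or stays at exceptional edges and is overtaken by the push. Applying this at all dyadic radii halves any sufficiently large bound on the fluctuations.

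Sections~\ref{sec:layers} and~\ref{sec:avg} introduce the layer map and its local averages. Sections~\ref{sec:join} and~\ref{sec:entropy} contain the multiscale and entropy estimates, which are combined in the barrier of Section~\ref{sec:barrier}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:upper} and its consequences in Section~\ref{sec:gff}. Section~\ref{sec:open} lists open problems.

\section{The layer map}\label{sec:layers}

Through Section~\ref{sec:upper}, $G$ satisfies the hypotheses of Theorem~\ref{thm:main}, with $\eps\le1/2$. Constants $c,C$ depend only on $d$ and $\eps$, and $N$ is large in terms of these parameters. Put
\[
 m=|E|,\qquad K=N/D\ge N^\eps,\qquad H=\lceil\log^3N\rceil .
\]
An event is \emph{negligible} if its probability is at most $e^{-cH}$. A union of polynomially many negligible events is negligible. A random field is \emph{invariant} if its law is preserved by the automorphisms of $G$.

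Let $E_v$ be the set of edges at $v$. For $f\in\R^E$ write $\bar f$ for its mean, and set
\[
 \tilde f=f-\bar f,\qquad f^-(v)=\min_{E_v}f,\qquad \osc_vf=\max_{E_v}f-\min_{E_v}f .
\]
Distances between edges are measured in the line graph.

Given $h\in\R^E$ and $\xi\in(0,\infty)^V$, consider the following service system. Vertex $v$ is a job of size $\xi(v)$. Each edge $e$ carries two \emph{tokens}, one owned by each endpoint, and both are released at time $h(e)$. A released token works at rate $1/2$ on its owner while the owner is unfinished, then on the other endpoint while that is unfinished, and then retires. Let $b(v)$ be the time at which $v$ is finished. The \emph{layer map} is
\[
 \Psi(h,\xi)(uv)=\max\{h(uv),b(u),b(v)\}.
\]
Abbreviate $h'=\Psi(h,\xi)$. A job is served at a rate between $1/2$ and $d$ once its first edge is released. An edge $e$ works at total rate one during $[h(e),h'(e)]$. Hence
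\begin{equation}\label{eq:basic}
 \frac{\xi(v)}d\le b(v)-h^-(v)\le2\xi(v),\qquad
 0\le h'(uv)-h(uv)\le\xi(u)+\xi(v),
\end{equation}
and $\sum_eh'(e)=\sum_eh(e)+\sum_v\xi(v)$. For a smooth convex $\Phi$, integrate $\Phi'$ against all work done, first edge by edge and then job by job. This gives
\begin{equation}\label{eq:convex}
 \sum_e\bigl(\Phi(h'(e))-\Phi(h(e))\bigr)\le\sum_v\xi(v)\,\Phi'\bigl(h^-(v)+2\xi(v)\bigr).
\end{equation}

Let $\xi_k(v)$, for $k\in\mathbb Z$ and $v\in V$, be independent exponential variables of mean one. A \emph{solution} is a sequence $h_k=\Psi(h_{k-1},\xi_k)$, $k\ge1$, with $h_0$ independent of $(\xi_k)_{k\ge1}$. The \emph{flat solution} $Z$ has $Z_0=0$.

\begin{lemma}[Layer representation]\label{lem:layers}
Start greedy allocation from integer loads that are all at most zero. Let $h_k(e)$ be the first time at which both endpoints of $e$ have load at least $k$. The process can be constructed so that $(h_k)_{k\ge0}$ is a solution.
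\end{lemma}

\begin{proof}
Use the random time change construction \cite[Chapter~6]{EK}: vertex $v$ moves from load $k-1$ to load $k$ when its arrival rate, integrated over its stay at $k-1$, reaches $\xi_k(v)$. During that stay, the edge $vw$ contributes rate $0$, $1/2$, or $1$ according as the load of $w$ is below, equal to, or above $k-1$. These are the service rates defining $\Psi(h_{k-1},\xi_k)$. They do not distinguish loads of $w$ that are at least $k$, so $h_0$ depends only on $(\xi_k)_{k\le0}$.
\end{proof}

A \emph{sweep} is a linear map on $\R^E$ of the following form. Copy the value at each edge to its two tokens. Visit the vertices in some order, and at $v$ replace the values on a set $I_v$ of tokens of $E_v$ by their mean. Finally, output at each edge the mean of its two tokens. A sweep is doubly stochastic, and its transpose is the sweep with the order reversed. It is \emph{full} at $v$ if $I_v$ consists of all $2d$ tokens of $E_v$, the vertex $v$ comes after all its neighbors, and no token owned by $v$ lies in an earlier set. In that case its entries indexed by $E_v\times E_v$ are at least $1/(2d)$. Define the \emph{slack}
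\[
 s_v(h,\xi)=\frac{\xi(v)}d-2\max_{w\sim v}\xi(w)-\osc_vh .
\]

\begin{lemma}[Differences of solutions]\label{lem:sweep}
For all $h,W\in\R^E$ and all $\xi$, there is a convex combination $P$ of sweeps with
\[
 \Psi(h+W,\xi)-\Psi(h,\xi)=PW .
\]
Whenever $s_v(h,\xi)>0$, the sweeps full at $v$ have total weight at least $\min\{1,s_v(h,\xi)/\osc_vW\}$. Moreover, $\norm{\Psi(h,\xi)-\Psi(h,\xi')}_2\le2\norm{\xi-\xi'}_2$.
\end{lemma}

\begin{proof}
The finishing times are the unique solution of
\[
 2\xi(v)=\sum_{w\sim v}\Bigl[(b(v)-h(vw))_++\bigl(b(v)-\max\{h(vw),b(w)\}\bigr)_+\Bigr].
\]
By uniqueness and \eqref{eq:basic}, $b$ is continuous in $(h,\xi)$. Thus $(h,\xi)\mapsto(h,b)$ is a homeomorphism onto $\{b>h^-\}$ with piecewise linear inverse. A \emph{cell} is a set of pairs $(h,\xi)$ on which the numbers $h(e)$ and $b(v)$ are distinct and occur in a prescribed order. The cells are finitely many open convex cones with dense union.

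On a cell, let $I_v$ be the set of tokens that work on $v$. Stamp each token with its release time, and visit the vertices in increasing order of $b$. The displayed equation says that
\[
 b(v)=\frac1{|I_v|}\Bigl(2\xi(v)+\sum_{\tau\in I_v}\operatorname{stamp}(\tau)\Bigr),
\]
and we make this number the new stamp of every token in $I_v$. At the end, both tokens of $e$ carry $\Psi(h,\xi)(e)$. So $\Psi$ is linear on the cell, and its derivative in $h$ is a sweep. If $s_v>0$ somewhere in the closure of the cell, then \eqref{eq:basic} shows that on the cell $b(v)>\max\{h(vw),b(w)\}$ for all $w\sim v$. The sweep is then full at $v$.

Cut the segment from $h$ to $h+W$ into finitely many pieces, each in the closure of one cell. Let $P$ be the average of their sweeps, weighted by length. The bound on the weight follows from $s_v(h+uW,\xi)\ge s_v(h,\xi)-u\osc_vW$.

On a cell, the derivative in $\xi$ is nonnegative, and its column sums are one by conservation of work. At least half the tokens of $I_v$ are owned by $v$ and carry their original stamps. Hence the largest row sum $\rho$ of $\partial b/\partial\xi$ satisfies $\rho\le2+\rho/2$. The operator norm of $\partial\Psi/\partial\xi$ is therefore at most $\sqrt{1\cdot4}=2$.
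\end{proof}

In particular, $\Psi$ preserves order, commutes with adding constants, and is nonexpansive in $h$ for $\ell^2$ and $\ell^\infty$. The difference of two solutions has constant mean. With $P$ as in the lemma, put $\Var_e(P,W)=P(W^2)(e)-(PW(e))^2$. Then
\begin{equation}\label{eq:diss}
 \sum_e\Var_e(P,W)=\norm W_2^2-\norm{PW}_2^2 .
\end{equation}
Furthermore, for $\eta>0$,
\begin{equation}\label{eq:active}
 s_v(h,\xi)\ge\eta\ \text{ and }\ \osc_vW\ge\eta
 \quad\Longrightarrow\quad
 \Var_e(P,W)\ge\frac{\eta^2}{4d}\quad(e\in E_v).
\end{equation}
Indeed, row $e$ gives weight at least $\eta/(2d\osc_vW)$ to each of two edges whose values differ by $\osc_vW$.

\section{Local averages}\label{sec:avg}

For $1\le r<D$, let $\pi^r(x,\cdot)$ be the probability measure on $V$ proportional to $e^{-\dist(x,\cdot)/r}$. For $r\ge D$, let it be uniform. By transitivity $\pi^r$ is symmetric. Define probability measures on $E$ by
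\[
 \nu^r_x(uv)=\frac{\pi^r(x,u)+\pi^r(x,v)}d,\qquad Q^r(uv,\cdot)=\frac{\nu_u^r+\nu_v^r}2 .
\]
The matrix $Q^r$ is symmetric and stochastic, and
\begin{equation}\label{eq:kernel}
 \sum_x\nu^r_x(e)=\frac2d,\qquad
 |\nu_x^r(e)-\nu_x^r(f)|\le\frac Cr\,\nu_x^r(f)\quad(e,f\in E_v).
\end{equation}
The $\pi^r(x,\cdot)$-mass beyond distance $rH$ is at most $Ne^{-H}$. An integrable invariant field $f$ satisfies $\E\nu_x^r(f)=\E\bar f$. Set
\[
 \cV(r)=\min\{r^2,Kr\}.
\]

\begin{lemma}[Concentration of averages]\label{lem:conc}
Let $h$ be a solution with deterministic $h_0$, and let $k\le T$ and $r\ge1$. Outside a negligible event,
\[
 |\nu_x^r(\tilde h_k)-\E\nu_x^r(\tilde h_k)|\le H\sqrt{T/\cV(r)} .
\]
For the flat solution the expectation is zero.
\end{lemma}

\begin{proof}
For $r\ge D$ the average vanishes. For $r<D$ we use the following theorem of Tessera and Tointon (\cite[Corollary~1.17]{TT1}, restated in \cite[Section~1]{TT2}). There are absolute constants $c_0,C_0>0$ such that the ball volumes of any connected locally finite vertex-transitive graph satisfy
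\[
 |B(n)|\le c_0n^2\quad\Longrightarrow\quad|B(n')|\le C_0\frac{n'}n|B(n)|\quad\text{for all }n'\ge n .
\]
Taking $n'=D$ gives $|B(r)|\ge c\cV(r)$. Therefore $\norm{\nu_x^r-1/m}_2^2\le\max_e\nu_x^r(e)\le C/\cV(r)$.

By Lemma~\ref{lem:sweep}, $\nu_x^r(\tilde h_k)$ is a function of $(\xi_1,\dots,\xi_T)$ with Euclidean Lipschitz constant $C\sqrt{T/\cV(r)}$. A $1$-Lipschitz function of independent standard exponentials deviates from its mean by more than $u$ with probability at most $Ce^{-cu}$ \cite{BL}. This proves the bound. The last assertion follows from invariance.
\end{proof}

The next lemma says that a high peak needs a broad base.

\begin{lemma}[From averages to maxima]\label{lem:peak}
Let $h$ be a solution with $\norm{\tilde h_0}_\infty\le M$. Let $r\ge1$, $\beta\ge0$, and $k\ge MrH^2$. The following event is negligible: $|\nu_x^r(\tilde h_i)|\le\beta$ for all $x$ and all $i<k$, but $\norm{\tilde h_k}_\infty>4\beta+3rH^3$.
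\end{lemma}

\begin{proof}
Put $\theta=1/(rH^2)$, $\mu_\pm=e^{\pm\theta\tilde h}$, and $\Xi(h)=\sum_e(\mu_+(e)+\mu_-(e))$. Consider one step from a state $h$ with $\bar h=0$. For $\vartheta=\pm\theta$, inequality \eqref{eq:convex} gives
\[
 \E\sum_ee^{\vartheta\tilde h'(e)}\le(1+\vartheta/m)^{-N}\Bigl[\sum_ee^{\vartheta h(e)}+\vartheta(1+O(\theta))\sum_ve^{\vartheta h^-(v)}\Bigr].
\]
The prefactor is $1-2\vartheta/d+O(\theta^2)$. Comparing the extreme value on each $E_v$ with the mean gives, for either sign,
\[
 \vartheta\sum_ve^{\vartheta h^-(v)}\le\frac{2\vartheta}d\sum_ee^{\vartheta h(e)}-\frac\theta d\sum_v\osc_ve^{\vartheta h}.
\]
Consequently
\begin{equation}\label{eq:drift}
 \E\,\Xi(h')\le(1+C\theta^2)\Xi(h)-c\theta\sum_v(\osc_v\mu_++\osc_v\mu_-).
\end{equation}

For any $\mu\in\R^E$ we have
\begin{equation}\label{eq:poincare}
 \sum_{e,f}Q^r(e,f)|\mu(e)-\mu(f)|\le CrH\sum_v\osc_v\mu .
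\end{equation}
To see this, join the two vertices sampled in the definition of $Q^r$ by a uniformly random geodesic, and bound the difference by the sum of the oscillations along it. The mean length is $O(rH)$, and by transitivity all vertices are used equally.

Suppose that all averages $\nu_x^r(h)$ lie in $[-\beta,\beta]$ and that $u=\norm h_\infty\ge\max\{4\beta,H/\theta\}$. Edges with $|h(e)|\ge0.9u$ carry at least half of $\Xi(h)$. If $h(e)\ge0.9u$, then $Q^rh(e)\le u/4$ and $h\ge-u$, so $Q^r(e,\{h\le0.8u\})\ge0.3$. On that set $\mu_+\le\mu_+(e)/2$. Negative values are treated in the same way with $\mu_-$. By \eqref{eq:poincare}, the sum in \eqref{eq:drift} is at least $c\,\Xi(h)/(rH)$, and so $\E\,\Xi(h')\le(1-\theta^2)\Xi(h)$. If instead $u<\max\{4\beta,H/\theta\}$, then $\Xi(h)\le2me^{4\theta\beta+H}$.

Let $y_i$ be the expectation of $\Xi(h_i)$ on the event that the averages are bounded by $\beta$ at all times before $i$. We have shown that
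\[
 y_{i+1}\le(1-\theta^2)y_i+C\theta^2me^{4\theta\beta+H}.
\]
Since $y_0\le2me^{\theta M}$ and $k\ge M/\theta$, it follows that $y_k\le Cme^{4\theta\beta+H}$. Markov's inequality finishes the proof.
\end{proof}

Write $\sigma_T^2=m^{-1}\E\norm{\tilde Z_T}_2^2$.

\begin{lemma}[First estimates]\label{lem:first}
For $1\le T\le K^4$ we have $\sigma_T^2\le H^7\sqrt T$. There is also $p_0=p_0(d)>0$ such that, for all $T\ge1$ and $v\in V$,
\[
 \frac1T\sum_{k=1}^T\Pp\bigl(s_v(Z_{k-1},\xi_k)\ge3\bigr)\ge p_0 .
\]
\end{lemma}

\begin{proof}
Apply Lemmas~\ref{lem:conc} and~\ref{lem:peak} with $r=T^{1/4}\le K$ and $\beta=HT^{1/4}$. They give $\norm{\tilde Z_T}_\infty\le4H^3T^{1/4}$ outside a negligible event. That event contributes $o(1)$ to $\sigma_T^2$, because \eqref{eq:basic} bounds the fourth moment of $\norm{\tilde Z_T}_\infty$ by a power of $N$.

With $\Phi(y)=y^2$, inequality \eqref{eq:convex} gives $\E\norm{\tilde h'}_2^2\le\norm{\tilde h}_2^2+8N-\frac2d\sum_v\osc_vh$. Summing over steps and using invariance, we get $T^{-1}\sum_{k=1}^T\E\osc_vZ_{k-1}\le4d$. Thus $\osc_vZ_{k-1}\le8d$ with time-averaged probability at least $1/2$. Independently of this, $\xi_k(v)/d-2\max_{w\sim v}\xi_k(w)\ge8d+3$ with a probability depending only on $d$.
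\end{proof}

\section{Joining distant edges}\label{sec:join}

Let $L=H^{C_1}$, where the constant $C_1\ge10$ is fixed in the proof of Proposition~\ref{prop:join}. Our target for the fluctuations after $T$ steps is
\[
 M(T)=L^{10}\max\Bigl\{1,\frac{\min\{\sqrt T,D\}}K\Bigr\}^{1/2}.
\]
Let $S\le N^{14}$ be a power of two. In this section we assume the following hypothesis, which is proved by induction in Section~\ref{sec:upper}:
\begin{equation}\tag{$\mathrm H_S$}
 \sigma_T\le2M(T)\quad\text{for every power of two }T<S .
\end{equation}

For a power of two $T\le S$, divide $\mathbb Z$ into blocks $(iT,(i+1)T]$. In each block run a solution that is flat at time $iT$. Put $a^T(v,k)=1$ if this solution has slack at least $3-(\log_2T)/H$ at $v$ in step $k$, and $a^T(v,k)=0$ otherwise. The threshold lies in $[2,3]$. Different blocks of $a^T$ are independent.

Probabilities in this section include an independent \emph{base time} $t$, uniform on $\{1,\dots,S\}$. All laws are periodic with period $S$, so shifting $t$ changes no probability.

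\begin{lemma}[Loss of activity]\label{lem:loss}
For powers of two $T\le T'\le S$,
\[
 \Pp\bigl(a^T(v,t)=1,\ a^{T'}(v,t)=0\bigr)\le\delta(T):=\min\{H^{10}T^{-1/2},\,L^{21}T^{-(1+\eps)/2}\}.
\]
\end{lemma}

\begin{proof}
First take $T'=2T$. The two solutions agree in the first half of a long block, so nothing is lost there. In the second half their difference $W$ starts, up to a constant, from a copy of $\tilde Z_T$. A loss at $(v,k)$ forces $\osc_vW_{k-1}\ge1/H$. By \eqref{eq:diss} and \eqref{eq:active}, the expected number of losses in the block is at most $CH^2m\sigma_T^2$. By invariance, the probability of a loss at $(v,t)$ is at most $CH^2\sigma_T^2/T$.

Since $K\ge D^\eps$, hypothesis $(\mathrm H_S)$ gives $\sigma_T^2\le4L^{20}T^{(1-\eps)/2}$. For $T>K^4$ this is at most $\sqrt T$. Together with Lemma~\ref{lem:first}, this gives $\sigma_T^2\le H^7\sqrt T$ for every power of two $T<S$. Now sum over the doublings from $T$ to $T'$.
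\end{proof}

We next define what it means for activity to connect two edges. A \emph{pattern} is an array $a(v,k)\in\{0,1\}$. A \emph{moving set} is a sequence $A=(A_k)$ of subsets of $E$. For lags $s,s'\ge0$ we use three kinds of \emph{tests}:
\[
\begin{array}{lll}
 \text{star test:}&a(v,t-s)\osc_v\one_{A_{t-s}},&\text{price }1;\\[2pt]
 \text{point test:}&|\one_{A_{t-s}}(e)-\one_{A_{t-s-1}}(e)|,&\text{price }1;\\[2pt]
 \text{bulk test:}&|\nu_x^r(A_{t-s})-\nu_x^r(A_{t-s'})|,&\text{price }r+|s-s'|/r .
\end{array}
\]
The prices reflect the estimates of Section~\ref{sec:entropy}.

A \emph{detector} $\cC$ is a deterministic finite nonnegative linear combination of tests. Its value is written $\cC_t(a,A)$. Its \emph{price} is the corresponding combination of prices, its \emph{mass} is the total coefficient of its star tests, and its \emph{depth} is the largest lag it involves. We say that $\cC$ \emph{joins} $e$ to $f$ at time $t$ in the pattern $a$ if
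\[
 \cC_t(a,A)\ge1\quad\text{for every moving set with }e\in A_t,\ f\notin A_t .
\]
Otherwise it \emph{fails}. Whether it fails depends only on the pattern within its depth before $t$.

Detectors are stable under changes of pattern. Suppose $\cC$ joins $e$ to $f$ in $a$, and its star tests at points where $a=1$ and $a'=0$ have total coefficient at most $1/2$. Then $2\cC$ joins $e$ to $f$ in $a'$. If each such loss has probability at most $\delta$, Markov's inequality gives
\begin{equation}\label{eq:stable}
 \Pp(2\cC\text{ fails in }a')\le\Pp(\cC\text{ fails in }a)+2\delta\operatorname{mass}(\cC).
\end{equation}

\begin{proposition}[Multiscale joining]\label{prop:join}
Assume $(\mathrm H_S)$, and let $\ell\ge1$ satisfy $S\ge L^7\ell^2$. For any edges $e,f$ at distance at most $\ell$ there is a detector of mass at most $L\ell$, price at most $L^8\ell$, and depth at most $L^7\ell^2$ that fails to join $e$ to $f$ in $a^S$ with probability at most $L^{-1/2}$.
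\end{proposition}

\begin{proof}
\emph{Scales.} Put $\ell_0=1$ and
\[
 \ell_{j+1}=\begin{cases}L\ell_j,&\ell_j^{\eps/2}<L^{20},\\ \ell_j^{1+\eps/2},&\text{otherwise}.\end{cases}
\]
Let $T_j$ be the power of two in $[L^6\ell_j^2,2L^6\ell_j^2)$. Let $J\ge1$ be the first index with $\ell_J\ge\ell$, and reset $\ell_J=\ell$ and $T_J=S$. For $j<J$,
\begin{equation}\label{eq:scales}
 (H+1)T_j\le T_{j+1},\qquad\ell_{j+1}\delta(T_j)\le1/L .
\end{equation}
For the second inequality, use the first term in $\delta$ in the first case of the recursion, and the second term in the second case. The first case occurs at most $40/\eps+1$ times. Hence $J\le C\log\log N$, with $C$ independent of $C_1$.

We prove the following for $1\le j\le J$, with a constant $B=B(d)\ge16$. Every ordered pair of edges at distance at most $\ell_j$ has a detector with
\[
 \text{mass}\le B^j\ell_j,\qquad\text{price}\le B^jL^7\ell_j,\qquad\text{depth}\le(H+1)T_{j-1},
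\]
that fails in $a^{T_j}$ with probability at most $q_j=3B^j/L$. Choose $C_1$ so that $L\ge B^{3J}$. Then every $q_j$ is at most $L^{-1/2}$, and the case $j=J$ is the proposition.

\emph{First scale.} Take a path $e=e_0,\dots,e_n=f$ with $n\le\ell_1$ and $e_{i-1},e_i\in E_{v_i}$. For every lag $s<HT_0$, include the point tests of all the $e_i$ with coefficient one, and the star tests of all the $v_i$ with coefficient $2/(p_0HT_0)$. The window contains at least $H-1$ independent blocks of $a^{T_0}$. By Lemma~\ref{lem:first} and Hoeffding's inequality, outside a negligible event each $v_i$ has $a^{T_0}=1$ at a fraction at least $p_0/2$ of the times in the window.

If $e\in A_t$ and $f\notin A_t$, then $A_t$ separates some pair $e_{i-1},e_i$. Either a point test equals one, or this pair is separated throughout the window and the star tests at $v_i$ contribute at least one. The mass is $O(\ell_1)$ and the price is $O(\ell_1HT_0)$. Double the detector and pass to $a^{T_1}$ using \eqref{eq:stable}, Lemma~\ref{lem:loss}, and \eqref{eq:scales}. This proves the case $j=1$.

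\emph{Induction step.} Let $\cC^{e',f'}$ be the detectors at scale $j$, taken to be zero for pairs at distance greater than $\ell_j$. We work first in $a^{T_j}$. Given $e,f$ at distance at most $\ell_{j+1}$, choose vertices $x_0\in e,\ x_1,\dots,\ x_n\in f$, with consecutive distances at most $\ell_j/4$ and $n\le C\ell_{j+1}/\ell_j$. Put $r=\ell_j/(4H)$ and $\nu_i=\nu^r_{x_i}$. Edges sampled from $\nu_i$ and $\nu_{i+1}$ are within distance $\ell_j$ of each other except with negligible probability. The same holds for $e$ and a sample from $\nu_0$, and for $f$ and a sample from $\nu_n$.

If $e\in A_t$ and $f\notin A_t$, one of the following occurs:
\[
 \nu_0(A_t)\le\tfrac12,\qquad\nu_n(A_t)>\tfrac12,\qquad\text{or}\qquad
 \nu_i(A_t)>\tfrac12\ge\nu_{i+1}(A_t)\ \text{ for some }i .
\]
In the first case, $4\sum_{e'}\nu_0(e')\cC^{e,e'}$ has value at least one, provided the failing $e'$ have $\nu_0$-measure at most $1/4$. The second case is handled in the same way by $4\sum_{f'}\nu_n(f')\cC^{f',f}$. By Markov's inequality, both provisos hold except with probability $8q_j+e^{-cH}$.

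For the third case, let $\phi_i(k)$ be the $(\nu_i\otimes\nu_{i+1})$-measure of the pairs whose detector fails at time $k$. Consider the detector
\begin{equation}\label{eq:wait}
 \frac{32}{HT_j}\sum_{0\le s<HT_j}\Bigl[\sum_{i'\in\{i,i+1\}}|\nu_{i'}(A_t)-\nu_{i'}(A_{t-s})|+\sum_{e',f'}\nu_i(e')\nu_{i+1}(f')\,\cC^{e',f'}_{t-s}\Bigr].
\end{equation}
Each bracket is at least $1/16-\phi_i(t-s)$. Indeed, either one of the two bulk tests is at least $1/4$, or $\nu_i(A_{t-s})\ge1/4$ and $\nu_{i+1}(A_{t-s})\le3/4$. In the latter case the pairs with $e'\in A_{t-s}$ and $f'\notin A_{t-s}$ have measure at least $1/16$. So \eqref{eq:wait} is at least one if the average of $\phi_i$ over the window is at most $1/32$.

The average of $\phi_i$ over one block has mean at most $q_j+e^{-cH}\le1/100$. It depends only on that block and the previous one, since the depths are at most $T_j$. Apply Hoeffding's inequality to the even and the odd blocks separately. The window average then exceeds $1/32$ only with negligible probability.

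Add the two end detectors and the $n$ detectors \eqref{eq:wait}, and double the sum. Each bulk test has price at most $r+HT_j/r\le L^7\ell_j$. The required bounds on mass, price, and depth follow if $B$ is large enough. By \eqref{eq:stable} and \eqref{eq:scales}, the probability of failure in $a^{T_{j+1}}$ is at most $8q_j+e^{-cH}+B^{j+1}/L\le q_{j+1}$.
\end{proof}

\section{Entropy of the dual weights}\label{sec:entropy}

A probability vector transported backward by sweeps can gain at most $\log m$ entropy. This makes all tests small on its level sets, whatever the sweeps are.

\begin{lemma}[Entropy budget]\label{lem:entropy}
Let $P_1,\dots,P_T$ be convex combinations of sweeps. Let $p_T$ be a probability vector on $E$, and put $p_{k-1}=P_k^{\mathsf T}p_k$. Call $v$ \emph{open} at step $k$ if every sweep in $P_k$ is full at $v$. Then
\begin{equation}\label{eq:ent1}
 \frac1T\sum_{k=1}^T\Bigl(\norm{p_k-p_{k-1}}_1+\sum_{v\text{ open at }k}\osc_vp_k\Bigr)\le C\sqrt{H/T}.
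\end{equation}
For $r\ge1$ and $0\le n\le T$,
\begin{equation}\label{eq:ent2}
 \frac1T\sum_{k=n}^T\sum_x\int_0^\infty|\nu_x^r(p_k>y)-\nu_x^r(p_{k-n}>y)|\,dy\le C\Bigl(r+\frac nr\Bigr)\sqrt{H/T}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta_k=\sum_ep_k(e)\log p_k(e)-\sum_ep_{k-1}(e)\log p_{k-1}(e)$. Then $\Delta_k\ge0$ and $\sum_k\Delta_k\le\log m\le H$.

Run one of the transposed sweeps of step $k$ on $p_k$. When a set $I$ of tokens with values $y_\tau$ and mean $\bar y$ is averaged, put
\[
 w_I=\sum_{\tau\in I}y_\tau,\qquad u_I=\sum_{\tau\in I}|y_\tau-\bar y|,\qquad j_I=\sum_{\tau\in I}y_\tau\log(y_\tau/\bar y).
\]
Pinsker's inequality gives $u_I\le\sqrt{2w_Ij_I}$. We claim that $\sum_Iw_I\le4d+2$. The total mass of the tokens is two, and each token is averaged at most twice. If $I$ contains a token that is not averaged again, then $w_I$ is at most $2d$ times the final value of that token. The remaining sets are disjoint and consist of untouched tokens. This proves the claim.

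Let $\langle\cdot\rangle$ denote the average over the sweeps in $P_k$. The step ends by merging, at each edge, the two tokens and the different sweeps. The quantity $2\Delta_k$ is the sum of $\langle\sum_Ij_I\rangle$ and the decrease of $\sum y\log y$ in this merging. By Cauchy--Schwarz,
\begin{equation}\label{eq:flux}
 \Bigl\langle\sum_Iu_I\Bigr\rangle\le C\sqrt{\Delta_k}.
\end{equation}
The left side bounds $\norm{p_k-p_{k-1}}_1$. If $v$ is open, each transposed sweep averages all tokens of $E_v$ before any of them is changed, so $u_{I_v}\ge\osc_vp_k$. Summing over $k$ and using Cauchy--Schwarz again proves \eqref{eq:ent1}.

The integral in \eqref{eq:ent2} is the supremum of $\nu_x^r(\Phi(p_k))-\nu_x^r(\Phi(p_{k-n}))$ over $1$-Lipschitz functions $\Phi$. For $0<\beta\le1$, put $\varphi(y)=\int_0^1\Phi(y(1-\beta z))\,dz$. Then
\[
 |\varphi(y)-\Phi(y)|\le\beta y,\qquad|\varphi'|\le1,\qquad|\varphi''(y)|\le\frac4{\beta y}.
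\]
The last bound follows by differentiating $\varphi'(y)=(\beta y^2)^{-1}\int_{(1-\beta)y}^yz\Phi'(z)\,dz$. In particular, both functions $4\beta^{-1}y\log y\pm\varphi(y)$ are convex.

Write $e_\tau$ for the edge of a token $\tau$, and fix the edge $e_I$ of one token in $I$. Convexity and \eqref{eq:kernel} give
\[
 \Bigl|\sum_{\tau\in I}\nu_x^r(e_\tau)\bigl(\varphi(\bar y)-\varphi(y_\tau)\bigr)\Bigr|\le\nu_x^r(e_I)\Bigl(\frac{4j_I}\beta+\frac{Cu_I}r\Bigr).
\]
The merging takes place at a single edge, so it obeys the same bound without the second term. These bounds do not depend on $\Phi$. Add them over the steps $k-n<i\le k$ and over $x$, using \eqref{eq:kernel} and \eqref{eq:flux}. With $\Sigma_k=\sum_{k-n<i\le k}\Delta_i$, the sum over $x$ in \eqref{eq:ent2} is at most
\[
 C\beta+\frac{C\Sigma_k}\beta+\frac Cr\sum_{k-n<i\le k}\sqrt{\Delta_i}.
\]
It is also at most $4/d$. Optimizing over $\beta$ therefore replaces the first two terms by $C\sqrt{\Sigma_k}$. Averaging over $k$ gives $C(\sqrt n+n/r)\sqrt{H/T}$, and $\sqrt n\le r+n/r$.
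\end{proof}

\section{The lifted barrier}\label{sec:barrier}

The field $U$ below is the same for every initial condition. This allows us to estimate it by invariance, even though the solutions it controls are arbitrary.

\begin{proposition}[Barrier]\label{prop:barrier}
Let $T\le N^{14}$ be a power of two, and assume $(\mathrm H_T)$. Let $r,M\ge1$ satisfy
\begin{equation}\label{eq:barrier-hyp}
 T\ge L^{17}r^2,\qquad T\ge L^2rM^2 .
\end{equation}
There is an invariant field $U\ge0$, determined by $\xi_1,\dots,\xi_T$, with $\E\bar U\le M/H$ and the following pathwise property. If $\beta\ge0$ and a solution $h$ satisfies
\[
 \norm{h_0}_\infty\le M,\qquad\nu_x^r(h_k-Z_k)\le\beta\quad(x\in V,\ k\le T),
\]
then
\[
 h_T-Z_T\le U+\beta+3M/H .
\]
The same holds, with another such field, when $h-Z$ is replaced by $Z-h$.
\end{proposition}

\begin{proof}
\emph{Construction.} Put $Q=Q^r$, $\ell=2rH$, and $\kappa=HM/T$. Let $\cC^{e,f}$ be twice the detectors of Proposition~\ref{prop:join} with $S=T$, and zero for pairs at distance greater than $\ell$. Let $k_*=L^7\ell^2$. By \eqref{eq:barrier-hyp} and $L\ge H^{10}$, the quantities
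\begin{equation}\label{eq:small}
 \frac{k_*}T,\qquad\operatorname{price}(\cC^{e,f})\sqrt{H/T},\qquad\operatorname{mass}(\cC^{e,f})\frac{H^2M^2}T
\end{equation}
are all at most $H^{-3}$. To make the family equivariant, take a uniformly random automorphism $\gamma$ and assign to $(e,f)$ the translate by $\gamma$ of $\cC^{\gamma^{-1}e,\gamma^{-1}f}$.

Define recursively $Y_0=0$ and
\[
 a(v,k)=\one\{s_v(Y_{k-1},\xi_k)\ge1\},\qquad Y_k=\Psi(Y_{k-1},\xi_k)+\kappa g_k .
\]
Here $g_k=1$ for $k\le k_*$. For $k>k_*$, let $g_k(e)$ be the probability, over $\gamma$ and $f\sim Q(e,\cdot)$ only, that the detector assigned to $(e,f)$ fails at time $k$ in the pattern $a$. Detectors look only backward, so the recursion is well defined. The pair $(Y,Z)$ is invariant, and $U_k=Y_k-Z_k$ satisfies $0\le U_k\le HM$. Set $U=U_T$.

\emph{Cost of the lift.} By Lemma~\ref{lem:sweep}, $U_k=P_k'U_{k-1}+\kappa g_k$, where $P_k'$ is the matrix based at $Z_{k-1}$. Since $U_0=0$, equation \eqref{eq:diss} gives
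\[
 \sum_{k,e}\Var_e(P'_k,U_{k-1})\le\sum_k\bigl(\norm{U_k}_2^2-\norm{P_k'U_{k-1}}_2^2\bigr)\le2mH^2M^2 .
\]
If $a^T(v,k)=1$ and $a(v,k)=0$, then $\osc_vU_{k-1}\ge1$. By \eqref{eq:active} and invariance, the expected number of such $k\le T$ is at most $CH^2M^2$ for each $v$. Proposition~\ref{prop:join}, the stability argument for \eqref{eq:stable}, and \eqref{eq:small} now give
\[
 \frac1T\sum_{k=1}^T\E\bar g_k\le L^{-1/2}+CH^{-3}+e^{-cH}\le H^{-2}.
\]
Therefore $\E\bar U=\kappa\sum_k\E\bar g_k\le M/H$.

\emph{Duality.} Fix $h$ as in the statement and put $W=h-Y$. Then
\[
 W_k=P_kW_{k-1}-\kappa g_k,\qquad\norm{W_k}_\infty\le2HM,
\]
where $P_k$ is the matrix based at $Y_{k-1}$. Fix an edge $e_*$ with $W_T(e_*)\ge0$; at the other edges there is nothing to prove. Let $p_T$ be the point mass at $e_*$, and put $p_{k-1}=P_k^{\mathsf T}p_k$. For $0\le k\le T$,
\[
 W_T(e_*)=\ip{p_k}{W_k}-\kappa\sum_{i>k}\ip{p_i}{g_i}.
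\]
Taking $k=0$ gives
\begin{equation}\label{eq:fewlifts}
 \frac1T\sum_{k=1}^T\ip{p_k}{g_k}\le\frac M{\kappa T}=\frac1H .
\end{equation}
For general $k$, use $W_k\le h_k-Z_k$, the bound $\norm{h_k-Z_k}_\infty\le M$, and the symmetry of $Q$. They give
\begin{equation}\label{eq:dual}
 W_T(e_*)\le\ip{p_k}{h_k-Z_k}\le\beta+M\norm{p_k-Qp_k}_1 .
\end{equation}
It remains to show that the time average of $\norm{p_k-Qp_k}_1$ is at most $3/H$.

\emph{Star tests.} If $a(v,k)=1$ and $v$ is not open at step $k$, then $\osc_vW_{k-1}\ge1$ by Lemma~\ref{lem:sweep}. By \eqref{eq:active},
\[
 \osc_vp_k\le\sum_{e\in E_v}p_k(e)\le4d\sum_{e\in E_v}p_k(e)\Var_e(P_k,W_{k-1}).
\]
These variances telescope:
\[
 \sum_{k,e}p_k(e)\Var_e(P_k,W_{k-1})=\sum_k\Bigl(\ip{p_{k-1}}{W_{k-1}^2}-\ip{p_k}{(W_k+\kappa g_k)^2}\Bigr)\le5H^2M^2 .
\]
Together with \eqref{eq:ent1}, this yields
\begin{equation}\label{eq:star}
 \frac1T\sum_{k,v}a(v,k)\osc_vp_k\le C\sqrt{H/T}+CH^2M^2/T .
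\end{equation}

\emph{Spreading.} Consider the moving sets $A^y_k=\{p_k>y\}$ for $y>0$. If a detector $\cC$ joins $e$ to $f$ at time $k$, then
\[
 (p_k(e)-p_k(f))_+\le\int_0^\infty\cC_k(a,A^y)\,dy .
\]
If it fails, we bound the left side by $p_k(e)$. Since $Q$ is symmetric and invariant under automorphisms, for $k>k_*$ we obtain
\[
 \norm{p_k-Qp_k}_1\le2\ip{p_k}{g_k}+2\sum_{e,f}Q(e,f)\,\E_\gamma\int_0^\infty(\gamma\cC^{e,f})_k(a,A^y)\,dy .
\]
For $k\le k_*$ the first term alone suffices.

Averaging over $\gamma$ spreads each test uniformly over an orbit of vertices or edges. Such an orbit has at least $N/2$ elements, and $\sum_{e,f}Q(e,f)=m$. After integration in $y$, the star, point, and bulk tests become the summands of \eqref{eq:star}, \eqref{eq:ent1}, and \eqref{eq:ent2}. The time average of the second term is therefore at most
\[
 C\max_{e,f}\Bigl(\operatorname{price}(\cC^{e,f})\sqrt{H/T}+\operatorname{mass}(\cC^{e,f})H^2M^2/T\Bigr)\le1/H,
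\]
by \eqref{eq:small}. Combining this with \eqref{eq:fewlifts} and \eqref{eq:dual} gives $W_T(e_*)\le\beta+3M/H$.

For the opposite inequality, subtract $\kappa g_k$ in the definition of $Y$, and use $U=Z-Y$ and $W=Y-h$. The remaining steps are unchanged.
\end{proof}

\section{The upper bound}\label{sec:upper}

We now apply the barrier at every dyadic radius, starting from the whole graph.

\begin{proposition}[Halving]\label{prop:halve}
Let $S\le N^{14}$ be a power of two, assume $(\mathrm H_S)$, and let $M(S)\le M\le N^4$. Let $h$ be a solution and $0\le k_0\le S$. Put $k_1=0$ if $h=Z$ and $k_0=0$ (the flat case), and $k_1=k_0+N^{10}$ otherwise. Then
\[
 \Pp\Bigl(\max_{k_1\le k\le S}\norm{\tilde h_k}_\infty>\frac M2\Bigr)\le N^3\,\Pp\Bigl(\max_{k_0\le k\le S}\norm{\tilde h_k}_\infty>M\Bigr)+e^{-cH}.
\]
\end{proposition}

\begin{proof}
Put $r_j=2^jL^3$, and let $J\le\log_2N$ be the first index with $r_J\ge D$. For $j<J$, let $T_j$ be the largest power of two not exceeding $\cV(r_j)M^2/H^4$. Then $\sum_jT_j\le N^9$. The deviation in Lemma~\ref{lem:conc} for horizon $T_j$ is at most $M/H$ at both radii $r_j$ and $r_{j+1}$.

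If $T_j\le S$, then \eqref{eq:barrier-hyp} holds with $T=T_j$ and $r=r_{j+1}$. The second condition follows from $\min\{r_j,K\}\ge L^3$. For the first it suffices to check that $M^2\ge L^{20}\max\{1,r_j/K\}$. This is immediate if $r_j\le K$ or $S\ge D^2$. In the remaining case $M^2\ge L^{20}\sqrt S/K$, so
\[
 S\ge T_j\ge\frac{Kr_jM^2}{2H^4}\ge r_j\sqrt S .
\]
Thus $r_j\le\sqrt S$, and the claim follows.

Let $I_J=[k_0,S]$. In the flat case put $I_j=I_J$. Otherwise obtain $I_j$ from $I_{j+1}$ by deleting its first $T_j$ times. Put $\beta_j=11(J-j)M/H$. Let $\cE_j$ be the event that
\[
 \norm{\tilde h_k}_\infty\le M\quad(k_0\le k\le S),\qquad|\nu_x^{r_j}(\tilde h_k)|\le\beta_j\quad(x\in V,\ k\in I_j).
\]
For $j=J$ the second condition is automatic. We claim that
\begin{equation}\label{eq:recursion}
 \Pp(\cE_j^c)\le5\,\Pp(\cE_{j+1}^c)+e^{-cH}.
\end{equation}

Fix $x$ and $k\in I_j$. If $k<T_j$, we are in the flat case, and Lemma~\ref{lem:conc} gives the required bound directly. Otherwise put $i=k-T_j$, so that $[i,k]\subset I_{j+1}$. Let $\cF_i$ be generated by $h_0,\xi_1,\dots,\xi_i$. Suppose that $\Pp(\cE_{j+1}^c\mid\cF_i)\le1/4$. In particular $\norm{\tilde h_i}_\infty\le M$.

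Let $Z'$ be the flat solution driven by $\xi_{i+1},\dots,\xi_k$, and let $U$ be the associated field from Proposition~\ref{prop:barrier} at radius $r_{j+1}$. By Markov's inequality and Lemma~\ref{lem:conc}, the following hold simultaneously with conditional probability at least $1/4$:
\begin{itemize}
\item the event $\cE_{j+1}$;
\item $\nu_x^{r_j}(U)\le4M/H$;
\item all averages of $\tilde Z'$ at radii $r_j$ and $r_{j+1}$ have absolute value at most $M/H$.
\end{itemize}
Apply the barrier to the solution $h_{i+\cdot}-\bar h_i$, with $\beta=\beta_{j+1}+M/H$. Its difference from $Z'$ is $\tilde h_{i+\cdot}-\tilde Z'$. On the event just described we obtain $\nu_x^{r_j}(\tilde h_k)\le\beta_{j+1}+9M/H$.

Now use Lemma~\ref{lem:conc} conditionally on $\cF_i$. Since the last bound has conditional probability at least $1/4$, the conditional mean of $\nu_x^{r_j}(\tilde h_k)$ is at most $\beta_{j+1}+10M/H$. Hence $\nu_x^{r_j}(\tilde h_k)\le\beta_j$ outside a conditionally negligible event. The lower bound is symmetric. By Doob's maximal inequality, $\Pp(\cE_{j+1}^c\mid\cF_i)$ exceeds $1/4$ for some $i$ with probability at most $4\Pp(\cE_{j+1}^c)$. A union bound over $x$ and $k$ proves \eqref{eq:recursion}.

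Iterating gives $\Pp(\cE_0^c)\le N^3\Pp(\cE_J^c)+e^{-cH}$. Finally, apply Lemma~\ref{lem:peak} with $r=r_0$ from the start of $I_0$. It requires a delay of at most $N^5$ steps, and no delay in the flat case. The resulting bound is $4\beta_0+3L^3H^3\le M/2$.
\end{proof}

Let $S_*$ be the largest power of two not exceeding $N^{14}$. Put
\[
 M_*=M(S_*)\le L^{10}(1+D/\sqrt N).
\]

\begin{proposition}[Fluctuations of the layers]\label{prop:layers}
Outside a negligible event, $\norm{\tilde Z_k}_\infty\le M_*$ for all $k\le S_*$. If $h$ is a solution with $\norm{\tilde h_0}_\infty\le N^3$, then outside a negligible event $\norm{\tilde h_k}_\infty\le M_*$ for all $N^{11}\le k\le S_*$.
\end{proposition}

\begin{proof}
Let $u_S=\Pp(\max_{k\le S}\norm{\tilde Z_k}_\infty>M(S))$. We prove by induction over powers of two $S\le S_*$ that
\[
 u_S\le(3N^3)^{\log_2S}e^{-cH},
\]
for one fixed $c>0$. The right side is negligible because $H\ge\log^3N$. The case $S=1$ follows from \eqref{eq:basic}.

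Suppose the bound holds up to $S<S_*$. Then $(\mathrm H_{2S})$ holds, since negligible events contribute $o(1)$ to second moments, as in Lemma~\ref{lem:first}. Compare $Z$ after time $S$ with a flat solution started at time $S$. By $\ell^\infty$ contraction, $\max_{k\le2S}\norm{\tilde Z_k}_\infty\le2M(S)$ except with probability $2u_S$. The flat case of Proposition~\ref{prop:halve}, with $M=2M(2S)$, gives $u_{2S}\le2N^3u_S+e^{-cH}$. This completes the induction, and also establishes $(\mathrm H_{S_*})$.

For the second assertion, contraction gives $\norm{\tilde h_k}_\infty\le N^3+M_*\le N^4$ for all $k\le S_*$, outside a negligible event. Apply Proposition~\ref{prop:halve} repeatedly until the bound is at most $M_*$. This takes $O(\log N)$ rounds, so the total delay is at most $N^{11}$ and the failure probability remains negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
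We first record a crude bound in the style of \cite{PTW}, valid for every $N$. For a load vector $x$, let $y_v=x_v-N^{-1}\sum_wx_w$ and $\Gamma=\sum_v\cosh(\theta y_v)$, with $\theta=c/N$. The generator of greedy allocation applied to $\Gamma$ is at most
\[
 -\frac\theta2\sum_{uv\in E}|\sinh\theta y_u-\sinh\theta y_v|+C\theta^2\Gamma
 \le-\frac\theta2\Bigl(\frac\Gamma N-1\Bigr)+C\theta^2\Gamma\le-\frac{\theta\Gamma}{4N}+\frac\theta2,
\]
if $c$ is small. Hence $\E\Gamma\le2N$ at every time. The total event rate is constant, so the same holds after every fixed number of allocations. It follows that $\E\Gap^2\le N^C$ and that $\{\Gap>N^2\}$ is negligible. This settles bounded $N$, and for large $N$ it reduces the theorem to a bound outside a negligible event.

Use the representation of Lemma~\ref{lem:layers}. Outside a negligible event, $1/d\le\bar h_k-\bar h_{k-1}\le3/d$ for all $1\le k\le S_*$. Suppose also that $\norm{\tilde h_k}_\infty\le M_*$ for $k_1\le k\le S_*$, and that $\max h_{k_1}\le t<\min h_{S_*}$. The minimum load $i$ and the maximum load $j$ at time $t$ then lie in $[k_1,S_*]$.

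Some edge has $h_{i+1}(e)>t$. If $j\ge i+2$, some edge has $h_{j-1}(f)\le t$, namely the edge through which a vertex reached load $j$. Therefore $(j-i-2)/d\le\bar h_{j-1}-\bar h_{i+1}\le2M_*$, and
\begin{equation}\label{eq:gap}
 \Gap(X_t)\le2dM_*+2 .
\end{equation}
From the flat start, Proposition~\ref{prop:layers} with $k_1=0$ gives \eqref{eq:gap} simultaneously for all $t\le2N^{12}$, outside a negligible event.

Next start from any load vector with gap at most $N^2$, shifted so that its maximum is zero. Once all loads are at least $k-1$, all of them reach $k$ within further time $\max_v\xi_k(v)$. So $0\le h_0\le N^3$ outside a negligible event. Proposition~\ref{prop:layers} with $k_1=N^{11}$ then gives \eqref{eq:gap} simultaneously for all $t\in[N^{12}/2,2N^{12}]$.

For a time $t>2N^{12}$, apply this to the state at time $t-N^{12}$, using the crude bound. For a fixed number of allocations, use the flat case if that number is at most $mN^{12}$, and otherwise restart $mN^{12}$ allocations earlier. Outside a negligible event, $mN^{12}$ allocations take a time in $[N^{12}/2,2N^{12}]$. Since $M_*\le(1+D/\sqrt N)\log^CN$, the theorem follows.
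\end{proof}

\section{Comparison with the free field}\label{sec:gff}

In this section $G$ is any connected vertex-transitive graph of degree $d$, and constants depend only on $d$. The lower bound is an application of the results of \cite{Ok}.

\begin{proposition}[Lower bound]\label{prop:lower}
For every $t\ge D^2$,
\[
 \E\Gap(X_t)\ge c\Bigl(\log N+\frac D{\sqrt N\log N}\Bigr).
\]
\end{proposition}

\begin{proof}
We use three facts from \cite{Ok}.
\begin{itemize}
\item $\E\Gap(X_t)\ge e^{-1}$ for $t\ge1/m$ (Lemma~5.3 there).
\item For $N$ large in terms of $d$, $\E\Gap(X_t)\ge c\log N$ for $t\ge(\log N)/(4d)$ (Proposition~7.5 there).
\item Suppose a map $F$ from $V$ to a Hilbert space moves by at most one along each edge. Suppose also that $R\ge8$ and that a permutation $\psi$ satisfies $\norm{F(v)-F(\psi(v))}\ge2R$ for all $v$. Then $\E\Gap(X_t)\ge cR/\sqrt N$ for $t\ge R^2$ (equation (7.4) there).
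\end{itemize}
Since $D\ge c\log N$, the first two facts give the term $\log N$. This term dominates unless $s=D/(4\log N)\ge32$, which we now assume.

Let $F(v)\in\R^V$ be the multiple of $e^{-\dist(v,\cdot)/s}$ with Euclidean norm $s/2$. By transitivity the normalizing factor does not depend on $v$. Along an edge, $F$ moves by at most $(e^{1/s}-1)s/2\le1$. If $\dist(u,v)=D$, the cosine of the angle between $F(u)$ and $F(v)$ is at most $Ne^{-D/s}=N^{-3}$. Hence $\norm{F(u)-F(v)}\ge s/2$. The pairs at distance $D$ form a regular graph of positive degree, so Hall's theorem provides a permutation with $\dist(v,\psi(v))=D$ for all $v$. Apply the third fact with $R=s/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gff} and Corollary~\ref{cor:iff}]
Let $R_{\max}$ be the largest effective resistance between two vertices. Tessera and Tointon \cite[Section~2]{TT2} proved that
\[
 c(1+D^2/N)\le R_{\max}\le C(1+D^2\log N/N).
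\]
The variance of $\eta_u-\eta_v$ is $d$ times the resistance between $u$ and $v$. A single pair gives $\mathcal R(G)\ge c\sqrt{R_{\max}}$, and the Gaussian maximal inequality gives $\mathcal R(G)\le C\sqrt{R_{\max}\log N}$. Thus
\[
 c\Bigl(1+\frac D{\sqrt N}\Bigr)\le\mathcal R(G)\le C\Bigl(1+\frac D{\sqrt N}\Bigr)\log N .
\]
Theorem~\ref{thm:gff} now follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}.

The last display also shows that (ii) and (iii) in the corollary are equivalent. Proposition~\ref{prop:lower} shows that (i) implies (iii). Under (iii), $D\le N^{3/4}$ for all large $N$, so Theorem~\ref{thm:main} gives (i).
\end{proof}

\section{Open problems}\label{sec:open}

The proof of Lemma~\ref{lem:loss} uses that $\sigma_T^2$ is eventually smaller than $\sqrt T$ by a power of $T$. This gain absorbs the logarithmic losses in the induction. It is not available on graphs that are one-dimensional at almost all scales.

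\begin{problem}[Graphs of nearly linear diameter]
Does Theorem~\ref{thm:main} hold for all vertex-transitive graphs of bounded degree, with a constant independent of $\eps$?
\end{problem}

We used union bounds over the whole graph at every scale, and the resulting power of the logarithm is unlikely to be sharp.

\begin{problem}[Exact order]
Is the long-time expected gap of order $\log N+D/\sqrt N$ on every vertex-transitive graph of bounded degree?
\end{problem}

The probability $p_0$ in Lemma~\ref{lem:first} decays rapidly with $d$, because positive slack requires one job to outlast all its neighbors.

\begin{problem}[Growing degree]
Does Theorem~\ref{thm:gff} hold with constants independent of the degree?
\end{problem}

\end{document}
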